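\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}

\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\IA}{\operatorname{IA}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Z}{\mathbb Z}

\title[Arithmetic in $\Out(F_3)$]
{Interpretation of arithmetic in $\Out(F_3)$\\
and in other groups of automorphisms\\ of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arithmetic is interpreted in the automorphism group and in the outer
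automorphism group of the free group of rank three. In particular, the
elementary theories of these groups are unstable and hereditarily
undecidable. The same holds in every finite rank $n\ge3$, for all
subgroups of finite index and for many subgroups of infinite index.
The method also applies to the loop braid groups, whose elementary
theories are undecidable from four components on, and whose Diophantine
problems are undecidable from five components on.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Olga Kharlampovich and Alexei Myasnikov \cite{KM} proved that the
elementary theory of the free group $F_n$ is decidable, and Zlil Sela
\cite{Sela} proved that it is stable. We consider the same two questions
for the groups $\Aut(F_n)$ and $\Out(F_n)$, and show that both answers are
negative already for $n=3$. The reason is that these groups interpret
the arithmetic $(\mathbb N,+,\times)$.

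Two earlier results point in this direction, but neither applies.
Vladimir Tolstykh \cite{Tolstykh} interpreted second-order logic in the
automorphism group of a free group of \emph{infinite} rank. The group
$\GL_n(\Z)$, $n\ge3$, interprets arithmetic by means of a Heisenberg
subgroup, an idea which goes back to Anatoly Mal'cev \cite{Malcev}.
However, undecidability does not pass from a quotient to the group. Nor
can the argument be lifted, because solvable subgroups of $\Out(F_n)$ are
virtually abelian \cite{BFH}. Thus $\Aut(F_n)$ and $\Out(F_n)$ contain no
Heisenberg group, no Baumslag--Solitar group $BS(1,2)$, and no wreath
product $\Z\wr\Z$.

Let $x_1,\dotsc,x_n$ be a basis of $F_n$, where $n\ge3$. For a nontrivial
element $w$ of $\langle x_1,\dotsc,x_{n-2}\rangle$, denote by $R(w)$ the
normal closure in $\Aut(F_n)$ of the automorphism which sends $x_n$ to
$x_nw$ and fixes the other generators.

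\begin{TheoremA}
Let $n\ge3$. Let $G$ be a subgroup of $\Aut(F_n)$ containing some $R(w)$,
or a subgroup of $\Out(F_n)$ containing the image of some $R(w)$. Then $G$
interprets arithmetic with parameters.
\end{TheoremA}

Taking for $w$ a power of $x_1$, we see that the theorem applies to
$\Aut(F_3)$, to $\Out(F_3)$, and more generally to every subgroup of finite
index in $\Aut(F_n)$ or $\Out(F_n)$, $n\ge3$. It also applies to the
normal closure of any nontrivial power of a Nielsen transvection. If
$n\ge4$, then $w$ can be chosen arbitrarily deep in the derived series.
Hence the theorem covers the kernel $\IA_n$ of $\Aut(F_n)\to\GL_n(\Z)$,
every term of its Andreadakis--Johnson filtration, lower central series
and derived series, and their images in $\Out(F_n)$.

Denote by $\Sigma_n$ the group of automorphisms of $F_n$ which send every
$x_i$ to a conjugate of some $x_j^{\pm1}$. This is the extended loop braid
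group. It contains with finite index the loop (or welded) braid group and
McCool's group of basis-conjugating automorphisms; see \cite{Damiani}.
The \emph{Diophantine problem} of a finitely generated group asks whether
a given finite system of equations with coefficients in the group has a
solution in it.

\begin{TheoremB}
Let $G$ be a subgroup of finite index in $\Sigma_n$. If $n\ge4$, then $G$
interprets arithmetic with parameters. If $n\ge5$, then the Diophantine
problem of $G$ is undecidable.
\end{TheoremB}

The parameters can be removed from the conclusions about decidability.
Recall that a theory is \emph{hereditarily undecidable} if it has no
decidable subtheory of the same signature.

\begin{TheoremC}
Let $G$ be as in Theorem \textup A, or as in Theorem \textup B with
$n\ge4$. Then the elementary theory $\Th(G)$, in the language of groups
without constants, is hereditarily undecidable, and
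$\Th(\mathbb N,+,\times)$ is many-one reducible to it. If $G$ is finitely
generated, then these two theories are many-one equivalent.
\end{TheoremC}

Here is the main idea, in the critical case of $\Out(F_3)$. Write
$F_3=\langle a,b,c\rangle$. Multiplying $c$ on the left and on the right
by elements of $A=\langle a,b\rangle$ gives two commuting copies of $A$ in
$\Out(F_3)$. Each is the centralizer of the other, so both are definable.
The cyclic group generated by the Dehn twist $t\colon a\mapsto ab$ is
also a centralizer, and it normalizes both copies. We show, by counting
subwords, that the equation
$$
a^8\,t^d(z)=z\,(ab^k)^8
$$
has a solution $z\in A$ if and only if $d$ divides $k$. So divisibility
is definable on $\langle t\rangle\cong\Z$, and then so is multiplication,
by a theorem of Raphael Robinson \cite{Robinson}. A single twist is
enough for this, which matters because $\Out(A)=\GL_2(\Z)$ has no
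subgroup isomorphic to $\Z^2$.

The ingredients have the following origins. The commuting free subgroups
are the groups of twists studied by Gilbert Levitt \cite{Levitt}. Camille
Horbez and Richard Wade \cite{HW} used them to recognize stabilizers of
free splittings algebraically, and statements like our
Lemma~\ref{lem:centralizer} are familiar to specialists. The counting
function in Lemma~\ref{lem:equation} is assembled from the quasimorphisms
of Robert Brooks \cite{Brooks}. Reading divisibility from the centralizers
of the elements $ut^d$ of a semidirect product is the method used by Tuna
Alt\i nel and Alexey Muranov for $\Z\wr\Z$ \cite[Lemma~5.1]{AM}.

Theorems A and B are proved in Section~\ref{sec:interpretations}, and
Theorem C in Section~\ref{sec:undecidability}.

\section{Generalities}

\subsection{Free groups and their automorphisms}

Automorphisms act on the left. We write $\iota_g$ for the inner
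automorphism $x\mapsto gxg^{-1}$, and $[\phi]$ for the outer class of
$\phi$. In a free group, roots are unique and the centralizer of a
nontrivial element is cyclic. Consequently, only the identity commutes
with nontrivial powers of two noncommuting elements. We use these facts
without comment.

Throughout the paper $n\ge3$, and
$$
a=x_{n-1},\quad c=x_n,\quad
B=\langle x_1,\dotsc,x_{n-2}\rangle,\quad
A=B*\langle a\rangle,\quad F=F_n=A*\langle c\rangle.
$$
An automorphism of $A$ is extended to $F$ by fixing $c$. For $x\in A$,
define automorphisms of $F$ which are the identity on $A$ by
$$
\rho_x(c)=cx,\qquad \lambda_x(c)=x^{-1}c,\qquad
\kappa_x(c)=x^{-1}cx,\qquad \varepsilon(c)=c^{-1}.
$$
The maps $\rho,\lambda,\kappa\colon A\to\Aut(F)$ are injective
homomorphisms. For $x,y\in A$ and $\alpha\in\Aut(A)$ we have
\begin{equation}\label{eq:relations}
\lambda_x\rho_y=\rho_y\lambda_x,\qquad
\kappa_x=\lambda_x\rho_x,\qquad
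\varepsilon\rho_x\varepsilon=\lambda_x,\qquad
\alpha\rho_x\alpha^{-1}=\rho_{\alpha(x)}.
\end{equation}
The last relation also holds with $\lambda$, $\kappa$ or $\iota$ in place
of $\rho$. The involution $\varepsilon$ commutes with $\alpha$, $\kappa_x$
and $\iota_x$.

\begin{lemma}\label{lem:complement}
If an automorphism $\phi$ of $F$ satisfies $\phi(A)=A$, then
$\phi(c)\in Ac^{\pm1}A$.
\end{lemma}

\begin{proof}
Write $\phi(c)=gvh$, where $g,h\in A$ and the reduced word $v$ begins and
ends with $c^{\pm1}$. Then $x_1,\dotsc,x_{n-1},v$ is a Nielsen reduced
basis of $F$. Such a basis consists of words of length one
\cite[Section~I.2]{LS}.
\end{proof}

\subsection{Definable sets}

``Definable'' means definable by a first-order formula with parameters.
A subset of $G^k$ is \emph{Diophantine} in a group $G$ if it is a
projection of the set of solutions of a finite system of equations with
coefficients in $G$. Diophantine sets are definable. The centralizer
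$C_G(X)$ of a finite set $X\subset G$ is Diophantine. So are the product
of two Diophantine subsets of $G$, and the set of $m$th powers of the
elements of a Diophantine subset.

To interpret arithmetic in $G$ with parameters, it suffices to find an
element $t$ of infinite order such that the subgroup $\langle t\rangle$
and the set $\{(t^k,t^l,t^{kl})\mid k,l\in\Z\}$ are definable. Indeed, this
interprets the ring $\Z$, in which $\mathbb N$ is the set of sums of four
squares.

\section{Two lemmas}

The first lemma will give us definable subgroups, and the second will
give divisibility.

\begin{lemma}\label{lem:centralizer}
Let $X\subset A$ contain two noncommuting elements, and let
$\phi\in\Aut(F)$.
\begin{enumerate}
\item If $[\phi]$ commutes with $[\rho_x]$ for all $x\in X$, then
$[\phi]=[\lambda_g\alpha]$ for some $g\in A$ and some $\alpha\in\Aut(A)$
fixing $X$ pointwise.
\item If $[\phi]$ commutes with $[\kappa_x]$ for all $x\in X$, then
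$[\phi]=[\alpha\varepsilon^j]$ for some $j\in\{0,1\}$ and some
$\alpha\in\Aut(A)$ fixing $X$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
We first determine the conjugacy classes fixed by the given
automorphisms. A conjugacy class of $F$ which does not meet $A$ has a
representative
$$
c^{e_1}g_1\dotsm c^{e_m}g_m,\qquad m\ge1,\quad e_i=\pm1,\quad g_i\in A,
$$
in which $g_i\ne1$ whenever $e_{i+1}=-e_i$, the indices being taken modulo
$m$. The sequence of pairs $(e_i,g_i)$ is determined by the class up to
rotation. The automorphism $\kappa_x$ acts on such sequences by replacing
every $g_i$ with $xg_ix^{-1}$. The automorphism $\rho_x$ replaces $g_i$
with
$$
xg_i,\qquad xg_ix^{-1},\qquad g_i,\qquad g_ix^{-1},
$$
according as $(e_i,e_{i+1})$ is $(1,1)$, $(1,-1)$, $(-1,1)$ or $(-1,-1)$.
These operations commute with rotation. Hence, if $\rho_x$ or $\kappa_x$
fixes the class, then its $m$th power fixes the sequence term by term.

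Suppose that the class is fixed by all $\rho_x$, $x\in X$. Then the
patterns $(1,1)$ and $(-1,-1)$ do not occur, so the pattern $(1,-1)$ does.
The corresponding $g_i$ is nontrivial and commutes with $x^m$ for all
$x\in X$, which is impossible. If instead the class is fixed by all
$\kappa_x$, $x\in X$, then all the $g_i$ are trivial for the same reason.
Thus the classes fixed by all $\rho_x$ are exactly those which meet $A$,
and the classes fixed by all $\kappa_x$ are exactly those which meet
$A\cup\langle c\rangle$.

In either case $\phi$ permutes the fixed classes. So every element of
$\phi(A)$ fixes a vertex of the Bass--Serre tree of $A*\langle c\rangle$.
Being finitely generated, $\phi(A)$ fixes a vertex
\cite[Section~I.6.5]{Serre}. Being nonabelian, it is conjugate into $A$.
Change $\phi$ within its outer class so that $\phi(A)\le A$. A free factor
of $F$ contained in $A$ is a free factor of $A$, and comparison of ranks
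gives $\phi(A)=A$. By Lemma~\ref{lem:complement}, after composing with
conjugation by an element of $A$, we may assume that
$$
\phi|_A=\alpha\in\Aut(A),\qquad \phi(c)=g^{-1}c^{e},\qquad
g\in A,\quad e=\pm1.
$$
Note that two automorphisms which are the identity on $A$ and have the
same outer class are equal, since $C_F(A)=\{1\}$.

Consider case (1). If $e=-1$, then $\phi=\rho_g\alpha\varepsilon$, and
\eqref{eq:relations} gives $\phi\rho_x\phi^{-1}=\lambda_{\alpha(x)}$. This
differs from $\rho_x$ when $x\ne1$, a contradiction. So $e=1$ and
$\phi=\lambda_g\alpha$. Now $\phi\rho_x\phi^{-1}=\rho_{\alpha(x)}$, whence
$\alpha(x)=x$ for all $x\in X$.

In case (2), the element $\phi(c)=g^{-1}c^e$ is conjugate into $A$ or
$\langle c\rangle$, so $g=1$. Hence $\phi=\alpha\varepsilon^j$ and
$\phi\kappa_x\phi^{-1}=\kappa_{\alpha(x)}$. Again $\alpha$ fixes $X$
pointwise.
\end{proof}

Let $\mathcal S$ be the group of automorphisms $\tau$ of
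$A=B*\langle a\rangle$ such that $\tau(B)=B$ and $\tau(a)\in BaB$. If
$\tau(a)=paq$ with $p,q\in B$, put
$$
\tau\cdot\beta=q\,\tau(\beta)\,p\qquad(\beta\in B).
$$
This element is characterized by
$\tau(a\beta a)\in Ba(\tau\cdot\beta)aB$, so we obtain an action of
$\mathcal S$ on the \emph{set} $B$. Let $M$ be the corresponding
permutation module over $\Z$, with basis $(e_\beta)_{\beta\in B}$, and let
$\|\cdot\|$ be the $\ell^1$-norm on $M$.

Define a map $P\colon A\to M$ as follows. In the reduced word for $z\in A$,
every occurrence of a subword $a\beta a$ with $\beta\in B$ contributes
$e_\beta$ to $P(z)$, and every occurrence of $(a\beta a)^{-1}$ contributes
$-e_\beta$. Here $\beta$ may be empty, and occurrences may overlap.
For all $y,z\in A$ and $\tau\in\mathcal S$,
\begin{gather}
P(\tau(z))=\tau\cdot P(z),\label{eq:equivariance}\\
\|P(yz)-P(y)-P(z)\|\le3.\label{eq:defect}
\end{gather}
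For \eqref{eq:equivariance}, observe that no letters $a^{\pm1}$ cancel when
$\tau$ is applied to a reduced word: a nontrivial element $\beta\in B$
between two mutually inverse letters is replaced by a conjugate of
$\tau(\beta)$. For \eqref{eq:defect}, suppose first that there is no
cancellation in the product $yz$. Then the norm is at most $1$, because
at most one counted occurrence crosses the junction. In general, write
$y=y's$, $z=s^{-1}z'$ and $yz=y'z'$ without cancellation. Apply the first
case three times and use $P(s^{-1})=-P(s)$.

\begin{definition}
Let $Q$ be an abelian subgroup of $\mathcal S$. An element $u\in A$ is a
\emph{marker} for $Q$ if there is $\beta\in B$ with trivial stabilizer in
$Q$ such that the part of $P(u)$ supported on the orbit $Q\cdot\beta$
equals $Ne_\beta$ for some $N\ge7$.
\end{definition}

\begin{lemma}\label{lem:equation}
Let $u$ be a marker for $Q$, and let $\sigma,\tau\in Q$. The equation
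\begin{equation}\label{eq:twisted}
u\,\tau(z)=z\,\sigma(u)
\end{equation}
has a solution $z\in A$ if and only if $\sigma\in\langle\tau\rangle$. In
that case it has a solution in the subgroup
$\langle\,\tau^j(u)\mid j\in\Z\,\rangle$.
\end{lemma}

\begin{proof}
Since $\sigma$ and $\tau$ commute, \eqref{eq:twisted} says exactly that
$z\sigma$ commutes with $u\tau$ in $A\rtimes Q$. If $\sigma=\tau^m$, then
$z=(u\tau)^m\tau^{-m}$ is a solution, and it lies in the indicated
subgroup.

Conversely, let $z$ be a solution. By \eqref{eq:equivariance} and
\eqref{eq:defect},
$$
\|P(u)+\tau\cdot P(z)-P(z)-\sigma\cdot P(u)\|\le6.
$$
Let $\beta$ and $N$ be as in the definition of a marker. Let
$f\colon M\to\Z$ be the sum of the coefficients over the orbit
$\langle\tau\rangle\cdot\beta$. Then $f$ is $\tau$-invariant and
$|f(v)|\le\|v\|$ for all $v\in M$. Therefore
$$
|f(P(u))-f(\sigma\cdot P(u))|\le6.
$$
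The first term equals $N$. The second equals $N$ if
$\sigma\cdot\beta\in\langle\tau\rangle\cdot\beta$, and $0$ otherwise.
As $N\ge7$, we have $\sigma\cdot\beta=\tau^m\cdot\beta$ for some $m$.
The stabilizer of $\beta$ in $Q$ is trivial, so $\sigma=\tau^m$.
\end{proof}

\section{Definable subgroups}

Let $\Gamma$ be $\Aut(F)$ or $\Out(F)$. To treat the two cases together,
define homomorphisms $\theta,\eta\colon A\to\Gamma$ and a subgroup $E$ of
order at most two by the following table:
$$
\begin{array}{c|ccc}
\Gamma&\theta(x)&\eta(x)&E\\ \hline
\Aut(F)&\iota_x&\kappa_x&\langle\varepsilon\rangle\\
\Out(F)&[\lambda_x]&[\rho_x]&\{1\}
\end{array}
$$
The map $\theta$ and the natural map $\Aut(A)\to\Gamma$ combine into an
embedding of $A\rtimes\Aut(A)$ in $\Gamma$. Indeed, if $\iota_x\alpha$ is
trivial, then $x$ commutes with $c$, so $x=1$ and $\alpha$ is trivial. If
$\lambda_x\alpha=\iota_g$, then $g$ normalizes $A$ and hence belongs to $A$.
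The equality $x^{-1}c=gcg^{-1}$ then gives $g=x=1$, and again $\alpha$ is
trivial.

We identify $\Aut(A)$ with its image in $\Gamma$. The group $E$
centralizes $\theta(A)\Aut(A)$ and $\eta(A)$, and $\theta(A)$ centralizes
$\eta(A)$. For $X\subset A$, let $S(X)$ be the pointwise stabilizer of $X$
in $\Aut(A)$.

\begin{lemma}\label{lem:C}
If $X\subset A$ contains two noncommuting elements, then
$$
C_\Gamma(\eta(X))=\theta(A)\,S(X)\,E,\qquad
C_\Gamma(\eta(X)\cup\theta(X))=S(X)\,E.
$$
\end{lemma}

\begin{proof}
The inclusions from right to left are clear. For $\Gamma=\Out(F)$, the
first equality is Lemma~\ref{lem:centralizer}(1).

For $\Gamma=\Aut(F)$, Lemma~\ref{lem:centralizer}(2) shows that an element
of $C_\Gamma(\eta(X))$ has the form $\iota_g\alpha\varepsilon^j$ with
$g\in F$ and $\alpha\in S(X)$. Then $\iota_g$ centralizes $\eta(X)$, that
is, $\kappa_x(g)=g$ for all $x\in X$. If $g\notin A$, let $g_0\in A$ be
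the part of $g$ preceding the first letter $c^{\pm1}$. The corresponding
part of $\kappa_x(g)$ is $g_0x^{-1}$, a contradiction when $x\ne1$. So
$g\in A$, which proves the first equality.

Finally, an element of $\theta(g)S(X)E$ conjugates $\theta(x)$ to
$\theta(gxg^{-1})$ for all $x\in X$. It can centralize $\theta(X)$ only if
$g=1$.
\end{proof}

\begin{lemma}\label{lem:X}
Let $A_0$ be either $A$ or $B$, and let $K_0$ be a nontrivial normal
subgroup of $A_0$. Then there is a finite set $X\subset K_0$ with
$S(X)=S(A_0)$. If $A_0$ is not cyclic, $X$ can be chosen to contain two
noncommuting elements.
\end{lemma}

\begin{proof}
If $A_0$ is cyclic, one nontrivial element of $K_0$ suffices, by uniqueness
of roots. Otherwise choose noncommuting $y_1,y_2\in K_0$. Let $X$ consist
of $y_1$, $y_2$, and the elements $gy_ig^{-1}$ with $g$ in a basis of $A_0$.
If $\alpha\in S(X)$, then $g^{-1}\alpha(g)$ commutes with $y_1$ and $y_2$
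for every such $g$. Hence $\alpha(g)=g$.
\end{proof}

\begin{proposition}\label{prop:data}
Let $G\le\Gamma$ be as in Theorem \textup A, or as in Theorem \textup B
with $n\ge4$. Then there exist a characteristic subgroup $K$ of $A$, a
subgroup $L$ of $G$, and a free abelian subgroup $Q$ of
$G\cap\mathcal S$ with basis $t_1,\dotsc,t_r$, $r\ge1$, such that:
\begin{enumerate}
\item $L$ is Diophantine in $G$, and $\theta(K)\le L\le\theta(A)E$;
\item every $\langle t_i\rangle$ is Diophantine in $G$;
\item $K$ contains a marker for $Q$.
\end{enumerate}
In the case of Theorem \textup B with $n\ge5$, one can take $r=2$.
\end{proposition}

\begin{proof}
In both cases we shall choose $K\ne\{1\}$ so that $G$ contains $\theta(K)$
and $\eta(K)$. Then (1) follows: choose $X\subset K$ by Lemma~\ref{lem:X}
with $A_0=A$, put $L=C_G(\eta(X))$, and apply Lemma~\ref{lem:C}.

\smallskip
\emph{The groups of Theorem \textup A.}
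Here $w\in B\setminus\{1\}$, and $R=R(w)$ is the normal closure of $\rho_w$.
Put
$$
K=\{\,x\in A\mid\rho_x\in R\,\}.
$$
By \eqref{eq:relations}, $K$ is a characteristic subgroup of $A$ containing
$w$, and $\lambda_x,\kappa_x\in R$ for all $x\in K$. Also
$\iota_x=\iota_c^{-1}\rho_x\iota_c\rho_x^{-1}\in R$ for $x\in K$. Thus $G$
contains $\theta(K)$ and $\eta(K)$.

For $y\in B$, let $s_y\in\mathcal S$ be the automorphism which is the
identity on $B$ and sends $a$ to $ay$. Interchanging $a$ and $c$ conjugates
$\rho_w$ to $s_w$, so $s_w\in G$. Put $t_1=s_w^2$ and $Q=\langle t_1\rangle$.

By Lemma~\ref{lem:X}, choose a finite set $X_B\subset K\cap B$ with
$S(X_B)=S(B)$, and put
$$
Y=X_B\cup\{w,awa^{-1}\}\subset K.
$$
The elements $w$ and $awa^{-1}$ do not commute. An automorphism
$\alpha\in S(B)$ fixes $awa^{-1}$ if and only if $a^{-1}\alpha(a)$ commutes
with $w$. Hence $S(Y)=\langle s_{w_0}\rangle$, where $w_0\in B$ generates
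$C_A(w)$. By Lemma~\ref{lem:C},
$$
D=C_G(\eta(Y)\cup\theta(Y))=G\cap(\langle s_{w_0}\rangle\times E).
$$
The squares of the elements of $D$ form a cyclic group containing $t_1$.
So $\langle t_1\rangle$ is the set of $2m$th powers of the elements of $D$,
for some $m\ge1$. This proves (2).

For (3), take
$$
u=(awawa^{-2}w)^7.
$$
This element lies in the normal closure of $w$ in $A$, hence in $K$, and
$P(u)=7e_w-7e_1$. Since $t_1\cdot\beta=w^2\beta$, the group $Q$ acts freely
on $B$, and the orbit of $w$ consists of the odd powers of $w$. This orbit
does not contain $1$, so $u$ is a marker.

\smallskip
\emph{The groups of Theorem \textup B.}
Now $\Gamma=\Aut(F)$. The groups $\theta(A)$ and $\eta(A)$ lie in
$\Sigma_n$, so there is a characteristic subgroup $K$ of finite index in
$A$ with $\theta(K),\eta(K)\le G$.

For $2\le j\le n-1$, let $\gamma_j$ send $x_j$ to $x_1^{-1}x_jx_1$, and let
$\varepsilon_j$ send $x_j$ to $x_j^{-1}$, the other generators being fixed.
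Choose $m\ge1$ so that $\gamma_j^m\in G$ and
$$
Y_j=\{\,x_i^m\mid 1\le i\le n-1,\ i\ne j\,\}\subset K.
$$
As $n\ge4$, the set $Y_j$ contains two noncommuting elements. Put
$$
D_j=C_G(\eta(Y_j)\cup\theta(Y_j)\cup\{\gamma_j^m\}).
$$
By Lemma~\ref{lem:C}, an element of $D_j$ has the form
$\alpha\varepsilon^k$, where $\alpha\in\Aut(A)$ is the identity on
$B_j=\langle\,x_i\mid i\le n-1,\ i\ne j\,\rangle$.
Lemma~\ref{lem:complement}, applied to $A=B_j*\langle x_j\rangle$, gives
$\alpha(x_j)=px_j^{\pm1}q$ with $p,q\in B_j$. Since $\alpha\in\Sigma_n$, we
have $q=p^{-1}$. Since $\alpha$ commutes with $\gamma_j^m$, the element $p$
commutes with $x_1^m$. Therefore
$$
\gamma_j^m\in D_j\le
\langle\gamma_j\rangle\times\langle\varepsilon_j\rangle
\times\langle\varepsilon\rangle.
$$
The squares of the elements of $D_j$ thus form a Diophantine subgroup
$\langle\gamma_j^{m_j}\rangle$ of $G$, with $m_j\ge1$.

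Put $t_1=\gamma_{n-1}^{m_{n-1}}$. If $n=4$, take $r=1$ and $\beta=x_2$. If
$n\ge5$, take $r=2$, $t_2=\gamma_2^{m_2}$ and $\beta=x_2x_3$. The $t_i$
commute and belong to $\mathcal S$. In the two cases, respectively,
\begin{align*}
\gamma_3^k\cdot\beta&=x_1^{k}x_2x_1^{-k},\\
\gamma_{n-1}^k\gamma_2^l\cdot\beta&=x_1^{k-l}x_2x_1^{l}x_3x_1^{-k}.
\end{align*}
So the $t_i$ are a basis of a free abelian group $Q$ in which $\beta$ has
trivial stabilizer. Choose $N\ge8$ with $u=(a\beta)^N\in K$. Then
$P(u)=(N-1)e_\beta$, and $u$ is a marker.
\end{proof}

\section{Interpretations of arithmetic}\label{sec:interpretations}

Keep the notation of Proposition~\ref{prop:data}, and let $u\in K$ be a
marker for $Q$.

\begin{proposition}\label{prop:div}
The relation
$\{\,(\tau,\sigma)\in Q^2\mid\sigma\in\langle\tau\rangle\,\}$
is Diophantine in $G$.
\end{proposition}

\begin{proof}
The group $Q=\langle t_1\rangle\dotsm\langle t_r\rangle$ is Diophantine, so
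it suffices to show that for all $\sigma,\tau\in Q$,
$$
\sigma\in\langle\tau\rangle
\quad\Longleftrightarrow\quad
(\exists y\in L)\ \ y\sigma\cdot\theta(u)\tau=\theta(u)\tau\cdot y\sigma.
$$
Every $y\in L$ belongs to $\theta(z)E$ for some $z\in A$. Recall that $E$
centralizes $\theta(A)\Aut(A)\cong A\rtimes\Aut(A)$. Hence the equation on
the right is equivalent to \eqref{eq:twisted}, and by
Lemma~\ref{lem:equation} it implies $\sigma\in\langle\tau\rangle$.

Conversely, if $\sigma\in\langle\tau\rangle$, the same lemma gives a
solution $z$ of \eqref{eq:twisted} which lies in $K$, because $K$ is
characteristic and contains $u$. Take $y=\theta(z)\in L$.
\end{proof}

\begin{proof}[Proof of Theorem \textup A and of the first assertion of
Theorem \textup B]
Identify $k\in\Z$ with $t_1^k$. The subgroup $\langle t_1\rangle$ is
definable, its group law is addition, and the parameter $t_1$ is the number
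$1$. By Proposition~\ref{prop:div}, divisibility is definable as well,
with the convention that $0$ divides only $0$.

Multiplication is now obtained by Robinson's method \cite{Robinson}, in
the form given in \cite[Lemma~5.1]{AM}. For integers $k$ and $s$,
$$
s=k(k+1)\ \Longleftrightarrow\
(\forall m)\bigl(s\mid m\leftrightarrow(k\mid m\wedge k+1\mid m)\bigr)
\wedge\bigl(2k+1\mid 2s-k\bigr).
$$
Indeed, the first condition on the right says that $s=\pm k(k+1)$. For the
plus sign, $2s-k=k(2k+1)$. For the minus sign, $2s-k=1-(k+1)(2k+1)$, which
is divisible by $2k+1$ only if $k\in\{0,-1\}$, and then both signs give
$s=0$. Finally,
$$
s=kl\ \Longleftrightarrow\ (k+l)(k+l+1)=k(k+1)+l(l+1)+2s.
$$
Thus $G$ interprets the ring $\Z$, and hence arithmetic.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem \textup B]
The group $\Sigma_n$ is finitely generated \cite{Damiani}, and so is $G$.
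Here $r=2$. For integers $k,l,s$, we have $s=kl$ if and only if there is
$g\in\langle t_2\rangle$ such that
$$
t_1^{l}g\in\langle t_1t_2\rangle
\qquad\text{and}\qquad
t_1^{s}g\in\langle t_1^{k}t_2\rangle.
$$
Indeed, the first condition says that $g=t_2^l$, and the second then says
that $s=kl$. By Proposition~\ref{prop:div}, the set
$\{(t_1^k,t_1^l,t_1^{kl})\mid k,l\in\Z\}$ is Diophantine.

A polynomial equation over $\Z$ can be effectively rewritten, with
additional unknowns, as a finite system of conditions of the forms $k=1$,
$s=k+l$ and $s=kl$. Translating these conditions gives a finite system of
equations over $G$ which is solvable exactly when the polynomial has an
integer zero. The latter question is undecidable by Matiyasevich's theorem
\cite{Matiyasevich}.
\end{proof}

\section{Undecidability}\label{sec:undecidability}

We use two known results. The first is deduced in
\cite[Proposition~6.4]{AM} from the work of Mostowski, Robinson and
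Tarski.

\begin{theorem}\label{thm:hereditary}
If a structure of finite signature interprets $(\mathbb N,+,\times)$ with
parameters, then its elementary theory is hereditarily undecidable.
\end{theorem}

\begin{theorem}[Bass, Lubotzky \cite{BL}; see also \cite{BFH}]
\label{thm:abelian}
Every abelian subgroup of $\Out(F_n)$ is finitely generated.
\end{theorem}

Theorem~\ref{thm:abelian} also holds for $\Aut(F_n)$, which embeds in
$\Out(F_{n+1})$. It allows us to recognize suitable parameters by a
first-order condition.

\begin{proof}[Proof of Theorem \textup C]
Hereditary undecidability follows from Theorems A, B and
\ref{thm:hereditary}.

Let $\delta(x,\bar p)$ and $\mu(x,y,z,\bar p)$ be formulae without
parameters which, for a suitable value of $\bar p$, define
$\langle t_1\rangle$ and the graph of its ring multiplication. Let
$\Theta(\bar p)$ be a formula expressing the following:
\begin{enumerate}
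\item $\delta(x,\bar p)$ defines an abelian subgroup $D$ of $G$;
\item with the group law as addition and $\mu(x,y,z,\bar p)$ as the graph
of multiplication, $D$ is an integral domain with identity;
\item in this ring $2\ne0$, and $D/2D$ has exactly two elements.
\end{enumerate}
By Section~\ref{sec:interpretations}, some tuple satisfies $\Theta$.

We claim that the ring $D$ is isomorphic to $\Z$ for \emph{every} tuple
satisfying $\Theta$. Its characteristic is not $2$, by (3). It is not an
odd prime either, since then $D=2D$. So $D$ is a domain of characteristic
zero, and its additive group is torsion-free. This group is finitely
generated by Theorem~\ref{thm:abelian}, and has rank one by (3). A ring
with identity whose additive group is infinite cyclic is isomorphic to
$\Z$, which proves the claim.

Given a sentence $\psi$ of arithmetic, we can effectively write a formula
$\psi^*(\bar p)$ of the language of groups saying that $\psi$ holds in the
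set of sums of four squares of $D$. Then
$$
(\mathbb N,+,\times)\models\psi
\quad\Longleftrightarrow\quad
G\models(\exists\bar p)\bigl(\Theta(\bar p)\wedge\psi^*(\bar p)\bigr).
$$
This is the required many-one reduction.

Suppose finally that $G$ is finitely generated. Then it has solvable word
problem, as do $\Aut(F_n)$ and $\Out(F_n)$. So $G$ is isomorphic to a group
with domain $\mathbb N$ and computable multiplication. The graph of a
computable function is definable in arithmetic, and this reduces $\Th(G)$
to $\Th(\mathbb N,+,\times)$.
\end{proof}

\section{Open questions}

In rank three, our definition of divisibility is Diophantine, but our
definition of multiplication uses a universal quantifier. No manipulation
of divisibility alone can remove it, because the existential theory of the
integers with addition and divisibility is decidable \cite{Lipshitz}.

\begin{question}
Is the Diophantine problem decidable in $\Out(F_3)$, or in $\Aut(F_3)$?
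\end{question}

An automorphism of $F_2$ which acts trivially on the abelianization is
inner. So the twist used in our proof is not available in $\IA_3$.

\begin{question}
Does $\IA_3$ interpret arithmetic?
\end{question}

\end{document}
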